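\documentclass[11pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremmain}{Theorem~\ref{thm:main}}
\newtheorem*{corollarymain}{Corollary~\ref{cor:main}}
\newtheorem*{theoremlocal}{Theorem~\ref{thm:local}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PA}{\mathrm{PA}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\QI}{\mathrm{QI}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\co}{\colon\thinspace}
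\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Quasi-isometric Rigidity of Symmetric Automorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mapping class groups are determined, up to finite groups, by their large-scale geometry. We prove the same for the symmetric automorphism groups and symmetric outer automorphism groups of free products of cyclic groups, outside of a few low ranks. These groups include the loop braid groups on at least four strands, and the outer automorphism groups $\Out(W_n)$ of the universal Coxeter groups for $n\geq 6$. In each case every quasi-isometry is at bounded distance from a commensuration, and for $\Out(W_n)$ it is at bounded distance from a left translation. The proof shows that a quasi-isometry is determined by its restriction to a large ball. It uses a twist projection which, in asymptotic cones, is locally constant away from one explicit subgroup.
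\end{abstract}

\maketitle

\section{Introduction}

A high point in the geometric study of mapping class groups is their quasi-isometric rigidity, proved by Behrstock, Kleiner, Minsky and Mosher \cite{BKMM} and by Hamenst\"adt \cite{Ham}, and extended by Bowditch \cite{Bow}. Much of the surrounding theory rests on the subsurface projections and distance formula of Masur and Minsky \cite{MM}. Automorphism groups of free groups and of free products are known to be rigid in several other senses. The abstract commensurator of $\Out(F_n)$ was computed by Farb and Handel \cite{FH} and by Horbez and Wade \cite{HW}. Guirardel and Horbez \cite{GH} proved that $\Out(F_n)$ is rigid for measure equivalence. They point to quasi-isometric rigidity as the missing counterpart, and to the lack of a distance formula as a main obstacle to understanding the word metric.

In this paper we solve the quasi-isometric rigidity problem for symmetric automorphism groups of free products of cyclic groups.

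Let $G=G_1*\dots*G_n$, where each $G_i=\langle a_i\rangle$ is a nontrivial cyclic group, finite or infinite. The \emph{pure symmetric automorphism group} $\PA(G)$ consists of the automorphisms that send each $a_i$ to a conjugate of itself. We write $\PO(G)$ for its image in $\Out(G)$. Two cases have received the most attention. When every factor has order $2$, the group $G$ is the \emph{universal Coxeter group} $W_n$, and $\PA(G)$ and $\PO(G)$ have finite index in $\Aut(W_n)$ and $\Out(W_n)$. When every factor is infinite, $\PA(G)$ is the McCool group. It has finite index in the \emph{loop braid group} $LB_n$, the group of motions of $n$ unknotted and unlinked circles in $\R^3$ \cite{Gol}.

For a finitely generated group $\Lambda$, let $\QI(\Lambda)$ be the group of quasi-isometries of $\Lambda$ modulo bounded distance. Let $\Comm(\Lambda)$ be the group of isomorphisms between finite index subgroups, modulo agreement on a finite index subgroup. Our main result is the following.

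\begin{theoremmain}[Quasi-isometric Rigidity]
Let $G$ be a free product of $n$ nontrivial cyclic groups. Let $\Lambda=\PO(G)$ with $n\geq 6$, or $\Lambda=\PA(G)$ with $n\geq 5$. If at most one factor has order $2$, both bounds may be lowered by one. Then:
\begin{enumerate}
\item the natural map $\Comm(\Lambda)\to\QI(\Lambda)$ is an isomorphism; and
\item every finitely generated group quasi-isometric to $\Lambda$ has a finite index subgroup which maps with finite kernel onto a finite index subgroup of $\Lambda$.
\end{enumerate}
\end{theoremmain}

The closest earlier result is due to Guerch \cite{Gue}, who proved that the natural map $\Out(W_n)\to\Comm(\Out(W_n))$ is an isomorphism for $n\geq5$. We do not use it to prove Theorem~\ref{thm:main}, but the two combine to compute the quasi-isometry group.

\begin{corollarymain}
The conclusions of Theorem~\ref{thm:main} hold for $LB_n$ with $n\geq4$, for $\Aut(W_n)$ with $n\geq5$, and for $\Out(W_n)$ with $n\geq6$. For $n\geq 6$, every quasi-isometry of $\Out(W_n)$ is at bounded distance from a left translation.
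\end{corollarymain}

Some bound on $n$ is necessary, since $\Out(W_3)$ is virtually free. The low ranks that we leave open are listed in Section~\ref{sec:future}.

A $\kappa$-\emph{quasi-isometry} is a $(\kappa,\kappa)$-quasi-isometric embedding with $\kappa$-dense image. We deduce Theorem~\ref{thm:main}, by the pigeonhole principle, from a unique continuation property.

\begin{theoremlocal}[Local Determination]
Let $\Lambda$ be as in Theorem~\ref{thm:main}. For every $\kappa$ there is $D$, and for every $\kappa$ and $D_0$ there is $r$, with the following property. A $\kappa$-quasi-isometry of $\Lambda$ that moves each point of the $r$-ball about the identity by at most $D_0$ moves each point of $\Lambda$ by at most $D$.
\end{theoremlocal}

Here is a summary of the proof. Write $G=A*G_x*G_y$. Conjugating the last two factors by elements of $A$ gives a subgroup $N\cong A\times A$. For a suitable $w\in A$, the \emph{twist projection} records how far $G_x$ has traveled along the axis of $w$. Its level sets in an asymptotic cone show that a quasi-isometry fixing a segment of length $L$ in one factor of $N$ preserves the other factor along certain segments of length $2L$. The same holds after changing the basis of $A$, and this forces the quasi-isometry to fix those longer segments. We then exchange the factors and repeat.

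The main difficulty is that $N$ is not isolated. Whenever $G_x$ and $G_y$ occupy the same position, they can conjugate each other, so other copies of $N$ branch off along the cosets of the diagonal. We call these cosets \emph{walls}. A flat could leave $N$ through a wall. We rule this out by counting directions: a flat that meets walls branches in three directions, while the flats that we transport branch in only two.

Several ingredients are adapted from earlier work. The twist projection is a version of the twisting numbers of Alibegovi\'c \cite{Ali} and Clay and Pettet \cite{CP}. Its bounded image property plays the part of the Bounded Geodesic Image theorems for subsurface, subfactor and submanifold projection \cite{MM,BF,SS}, and Behrstock \cite{Beh} used such properties to obtain locally constant maps on asymptotic cones. Section~\ref{sec:trees} uses the retraction of Handel and Mosher \cite{HM} and the approximating trees of Levitt and Paulin \cite{LP}. Recognizing directions in a cone by their branching goes back to \cite{KL,KKL}. Lemma~\ref{lem:slides} is in the spirit of the work of Farb and Mosher on fiber-preserving quasi-isometries \cite{FM}. For the passage from discreteness to commensurations, compare Schwartz \cite{Sch} and Margolis \cite{Mar}.

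The sections are arranged as follows.

Section~\ref{sec:groups} introduces the subgroups we need, together with positions, walls and the element $w$.

Section~\ref{sec:trees} proves two estimates on the word metric, using a model of the group by trees.

Section~\ref{sec:twist} defines the twist projection and describes the relevant part of an asymptotic cone.

Section~\ref{sec:rectangles} is the topological core of the paper. It shows that homeomorphisms of the cone transport rectangles inside $N$.

Section~\ref{sec:local} proves the Local Determination theorem, and Section~\ref{sec:main} deduces rigidity. Section~\ref{sec:future} collects some questions.

\section{Twist Subgroups and Walls}\label{sec:groups}

For any free product, the automorphisms that restrict to a conjugation on each factor are generated by the \emph{partial conjugations}. These conjugate one factor by an element of one factor and fix the others. This goes back to Fouxe-Rabinovitch \cite{FR}, and the factors need not be indecomposable; see also \cite{McM,GL}. In particular $\PA(G)$ is generated by the automorphisms $\chi_{ij}\co a_i\mapsto a_j^{-1}a_ia_j$.

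Set $\Gamma:=\PO(G)$, with a left-invariant word metric $d$. We treat two cases at once.
\begin{itemize}
\item In the \emph{outer case}, $\Lambda:=\Gamma$, and every pair $(x,y)$ of distinct indices is \emph{admissible}.
\item In the \emph{based case}, $\Lambda\leq\Gamma$ is generated by the $\chi_{ij}$ with $j\neq n$, and the admissible pairs are those with $y=n$.
\end{itemize}
In the based case, extension by the identity on $G_n$ identifies $\PA(G_1*\dots*G_{n-1})$ with $\Lambda$. Choosing representatives that fix $a_n$ and then killing $G_n$ defines a retraction $\Gamma\to\Lambda$. So $\Lambda$ is undistorted, and we give it the metric $d$. After adding an auxiliary last factor, the based case therefore covers the groups $\PA$ of Theorem~\ref{thm:main}.

Fix an admissible pair and write $G=A*G_x*G_y$, where $A$ is generated by the remaining factors. For each factor $G_k$ of $A$, write $A=B_k*G_k$ in the same way. The hypotheses of Theorem~\ref{thm:main} give the following, which we assume throughout:
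\begin{center}
\emph{$A$ has at least three factors, and no $B_k$ is virtually cyclic.}
\end{center}
Centralizers of nontrivial elements of $G$ are cyclic. Hence finite index subgroups of $B_k$ have trivial centralizer in $G$.

For $u\in A$, let $\lambda_u$ be the automorphism $a_x\mapsto u^{-1}a_xu$, and let $\rho_u$ be the automorphism $a_y\mapsto u^{-1}a_yu$, each fixing the other generators. We obtain commuting embeddings $\lambda,\rho\co A\to\Lambda$, and we put
$$N:=\lambda(A)\times\rho(A),\qquad H=H_{xy}:=\langle\chi_{ij} : j\neq x,y\rangle\leq\Lambda.$$
The group $H$ is generated by $N$ and $\PA(A)$, where $\PA(A)$ fixes $a_x$ and $a_y$. For $\alpha\in\PA(A)$ we have $\alpha\lambda_u\alpha^{-1}=\lambda_{\alpha(u)}$ and $\alpha\rho_u\alpha^{-1}=\rho_{\alpha(u)}$. So $\lambda(A)$ and $\rho(A)$ are normal in $H$.

Let $\Gamma_A\leq\Gamma$ consist of the classes with a representative that fixes $A$ pointwise. That representative is unique, and we identify the class with it. By the generation statement above, applied to $A*G_x*G_y$, the group $\Gamma_A$ is generated by $\chi_{xy}$, $\chi_{yx}$, and the elements $\lambda_{a_k},\rho_{a_k}$ with $a_k\in A$. A \emph{path in $\Gamma_A$} means a path in the corresponding Cayley graph.

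\begin{definition}[Positions]
Let $\gamma\in\Gamma_A$. The \emph{position} $\bp(\gamma)\in A$ is the maximal prefix lying in $A$ of the normal form of $\gamma^{-1}(a_x)$ in $A*G_x*G_y$. The position $\bq(\gamma)$ is defined in the same way from $\gamma^{-1}(a_y)$.
\end{definition}

For example, $\lambda_p\rho_q$ has positions $(p,q)$.

\begin{lemma}[Walls]\label{lem:walls}
\leavevmode
\begin{enumerate}
\item The element $\bq(\gamma)\bp(\gamma)^{-1}$ is constant along every path in $\Gamma_A$ that avoids $N$.
\item For $q,u,v\in A$, the element $\rho_q\chi_{yx}\lambda_u\rho_v$ has positions $(u,qu)$. If $v=u$, it equals $\lambda_u\rho_{qu}\chi_{yx}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the first syllables outside $A$ of $\gamma^{-1}(a_x)$ and of $\gamma^{-1}(a_y)$. Suppose they lie in different factors. Then no syllables outside $A$ cancel or merge when $\gamma^{-1}$ is applied to a normal form. Since $a_x$ and $a_y$ are images of conjugates of themselves, each of $\gamma^{-1}(a_x)$ and $\gamma^{-1}(a_y)$ has just one syllable outside $A$. That is, $\gamma\in N$.

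So for $\gamma\notin N$ the two syllables lie in the same factor. Passing from $\gamma$ to $\gamma s$ applies $s^{-1}$ to both words. If $s\in N$, both positions are multiplied on the right by the same element. If $s$ is $\chi_{xy}^{\pm1}$ or $\chi_{yx}^{\pm1}$, then $s$ respects the decomposition $A*(G_x*G_y)$ and neither position changes. This proves (1). Part (2) is a direct computation, using that $\chi_{yx}$ commutes with $\lambda_u\rho_u$.
\end{proof}

\begin{lemma}[Centralizers]\label{lem:centralizer}
If $\theta\in\Gamma$ commutes with a finite index subgroup of $\lambda(B_k)$ for every factor $G_k$ of $A$, then $\theta\in\rho(A)$. The same holds with $\lambda$ and $\rho$ exchanged.
\end{lemma}

\begin{proof}
Let $\lambda(B_k')$ be the subgroups in question, with $B_k'$ normal in $B_k$. Put $A^+:=A*G_y$. Take a cyclic word of length at least two in $A^+*G_x$. The automorphism $\lambda_u$ conjugates each of its $A^+$-syllables by $u$, so its conjugacy class is not fixed by all of $\lambda(B_k')$. The classes fixed by $\lambda(B_k')$ are therefore exactly those that are elliptic in $A^+*G_x$, and $\theta^{\pm1}$ permutes them. It follows that $\theta$ has a representative $\Theta$ with $\Theta(A^+)=A^+$. Since $G=A^+*\Theta(G_x)$, the element $\Theta(a_x)$ is an $A^+$-conjugate of $a_x$. So we may also assume $\Theta(a_x)=a_x$.

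Now $\Theta\lambda_u\Theta^{-1}$ fixes $A^+$ and conjugates $a_x$ by $\Theta(u)$. Hence $\Theta$ fixes $B_k'$ pointwise. For $b\in B_k$, the element $b^{-1}\Theta(b)$ centralizes $B_k'$ and so is trivial. Thus $\Theta$ fixes $A$. Finally $A^+=A*\Theta(G_y)$, so $\Theta(a_y)$ is an $A$-conjugate of $a_y$.
\end{proof}

\begin{lemma}[Rigid Elements]\label{lem:rigid}
There are elements $w,w'\in A$ of infinite order such that:
\begin{enumerate}
\item neither lies in a proper free factor of $A$, and the stabilizer in $\Gamma$ of the conjugacy class of either one is $\Gamma_A$; and
\item for all $\alpha\in\Aut(A)$, the groups $\langle w\rangle$ and $\langle\alpha(w')\rangle$ intersect trivially.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be a characteristic free subgroup of finite index in $A$. Kapovich, Schupp and Shpilrain \cite{KSS} show that a generic cyclically reduced word in $F$ is not a proper power, is shortest in its $\Aut(F)$-orbit, and has $\Aut(F)$-stabilizer generated by conjugation by the word itself. Let $w,w'$ be two such words of different lengths. Uniqueness of roots in $F$ gives (2).

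Because of its stabilizer, $w$ lies in no proper free factor of $F$. By the Kurosh theorem, it then lies in no proper free factor of $A$. Suppose $\Phi\in\Aut(G)$ fixes $w$. The groups $A\cap\Phi^{\pm1}(A)$ are free factors of $A$ containing $w$, so $\Phi(A)=A$. After composing with conjugation by a power of $w$, the automorphism $\Phi$ fixes $F$, and hence $A$, pointwise. The same argument applies to $w'$.
\end{proof}

We fix $w$ and $w'$ from now on, and put $P:=\langle\lambda_w\rangle\times\rho(A)$. The letter $C$ denotes constants that depend only on the choices made so far.

\section{Cactus Trees}\label{sec:trees}

The subgroups $N$ and $\Gamma_A$ need not be undistorted in $\Gamma$. This section proves two weaker statements that suffice for our purposes.

\subsection{Zigzags}

A \emph{lollipop} for $G_i$ is an edge, called the \emph{stalk}, ending in a loop labeled $a_i$ if $G_i$ is infinite and in a vertex with group $G_i$ otherwise. Let $T_0$ be the Bass--Serre tree of the wedge of the $n$ lollipops, and let $o\in T_0$ be the standard lift of the wedge point. Let $T_A\subset T_0$ be the minimal $A$-invariant subtree. We identify $A$ with the orbit $Ao\subset T_A$.

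A \emph{cactus tree} is a locally finite cocompact $G$-tree $T$ with trivial edge stabilizers, in which the axes of distinct conjugates of the infinite factors share no edge. Let $M_i(T)$ be the axis or the fixed vertex of $a_i$. The \emph{shape} of $T$ is its minimal subtree, up to equivariant homeomorphism. If $\Phi$ represents $\gamma\in\Gamma$, then $\gamma T$ is the tree $T$ with $g$ acting as $\Phi^{-1}(g)$.

In the quotient of a cactus tree, the axes give edge-disjoint cycles, and their number is the first Betti number. So they are embedded, and there are no other embedded cycles. The quotient therefore determines a free factorization of $G$ by conjugates of the $G_i$. It follows that $\Gamma$ acts on shapes with finitely many orbits. Stabilizers are finite, and that of $T_0$ is trivial. Fix orbit representatives including $T_0$. For each shape $T$, choose $[T]\in\Gamma$ such that $[T]^{-1}T$ is a representative.

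A \emph{collapse} is an equivariant map that, after subdivision, collapses some finite subtrees to points. Only finitely many shapes of locally finite trees with trivial edge stabilizers are related to a given one by a collapse, or by an equivariant fold of two edges. Hence a bounded number of such moves changes $[T]$ by a bounded amount.

A \emph{zigzag} is a sequence of cactus trees in which consecutive terms are related by a collapse, in one direction or the other. Sliding the foot of the $i$th stalk around the $j$th lollipop gives a zigzag from $T_0$ to $\chi_{ij}T_0$. We conclude:
\begin{itemize}
\item $\gamma T_0$ and $\gamma'T_0$ are joined by a zigzag of length at most $Cd(\gamma,\gamma')$; and
\item if $T$ and $T'$ are joined by a zigzag of length $k$, then $d([T],[T'])\leq Ck$.
\end{itemize}
A \emph{track} is a choice of one point in each tree of a zigzag, compatible with the collapses. Every point of the last tree lies on a track.

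\subsection{Positions Along a Zigzag}

Define a left-invariant metric on $A$ by $d_*(u,v):=d(\rho_u,\rho_v)$. Extend it to a pseudometric on $T_A$ by replacing each point with a nearest point of $A$.

\begin{lemma}\label{lem:positions}
\leavevmode
\begin{enumerate}
\item \textbf{Lipschitz}: The maps $\bp,\bq\co(\Gamma_A,d)\to(A,d_*)$ are Lipschitz.
\item \textbf{Product}: The map $(p,q)\mapsto\lambda_p\rho_q$ is a bi-Lipschitz bijection $(A,d_*)^2\to(N,d)$.
\item \textbf{Bounded Turning}: Every segment $[z,z']\subset T_A$ has $d_*$-diameter at most $Cd_*(z,z')+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma,\gamma'\in\Gamma_A$, and take a zigzag of length $k\leq Cd(\gamma,\gamma')$ from $\gamma T_0$ to $\gamma'T_0$. At both ends the minimal $A$-subtree is $T_A$. Call $(z,z')\in T_A\times T_A$ \emph{linked} if some track from $z$ to $z'$ lies in the minimal $A$-subtrees. Collapses commute with medians and with nearest point projection to these subtrees. This gives three sources of linked pairs.
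\begin{itemize}
\item The pair $(\bp(\gamma),\bp(\gamma'))$ is linked, by projecting a track that stays in $M_x$. The same holds for $\bq$.
\item The pair $(z,z)$ is linked if $z$ is a branch point of $T_A$, since $z$ is the median of three points of $\partial A$.
\item The median of three linked pairs is linked.
\end{itemize}

Given two linked pairs, attach lollipops for $G_x$ and $G_y$ to the minimal $A$-subtrees along the two tracks. This produces a new zigzag of length $k$. Attaching them to $T_A$ at $p,q\in A$ gives the tree $\lambda_p\rho_qT_0$. Taking one of the pairs to be $(o,o)$, we find that $d_*(z,z')\leq Ck+C$ for every linked pair $(z,z')$. The same bound holds for the metric defined using $\lambda$ in place of $\rho$.

This proves (1). It also shows that the metrics defined by $\lambda$ and $\rho$ are bi-Lipschitz equivalent, which gives (2). For (3), take $\gamma=\rho_q$ and $\gamma'=\rho_{q'}$, and let $z\in[q,q']$ be a branch point. The median of the linked pairs $(q,q')$, $(q,q)$ and $(z,z)$ is $(q,z)$. Hence $d_*(q,z)\leq Cd_*(q,q')+C$.
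\end{proof}

\subsection{Paths of Small Diameter}

Write $\|\gamma^{-1}w\|$ for the translation length of $w$ in $\gamma T_0$. Only finitely many conjugacy classes have length below a given bound. So by Lemma~\ref{lem:rigid},
\begin{equation}\label{eq:short}
\text{each set }\{\gamma\in\Gamma:\|\gamma^{-1}w\|\leq r\}\text{ lies in a bounded neighborhood of }\Gamma_A.
\end{equation}

\begin{lemma}[Small Paths]\label{lem:paths}
Any $\gamma,\gamma'\in\Gamma_A$ are joined by a path in $\Gamma_A$ of $d$-diameter at most $Cd(\gamma,\gamma')$.
\end{lemma}

\begin{proof}
Let $T$ be a cactus tree and $K\subset T$ a finite subtree. Let $K_i$ be the convex hull of $G_iK\cup M_i(T)$. Define $T(K)$ by gluing the spaces $G\times_{G_i}K_i$ along their common subspace $G\times K$. This is a union of trees glued along subtrees in the pattern of the Bass--Serre tree of $G_1*\dots*G_n$, so it is a tree. It maps equivariantly to $T$, and the map is injective on each $K_i$. Hence $T(K)$ is a cactus tree. A collapse $T\to T'$ taking $K$ onto $K'$ takes $K_i$ onto $K_i'$, and so induces a collapse $T(K)\to T'(K')$.

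We may assume $\gamma=1$. Put $T:=\gamma'T_0$, and take a zigzag of length $k\leq Cd(1,\gamma')$ from $T_0$ to $T$. Let $K\subset T$ be a finite subtree containing $o$. Choose tracks through the vertices of $K$, using for $o$ a track from $o$ to $o$. Their convex hulls give a zigzag of length $k$ from $T_0(K^0)$ to $T(K)$, for some subtree $K^0$ containing $o$. The tree $T_0(K^0)$ contains an invariant copy of $T_0$, so it has the shape of $T_0$. Therefore $d(1,[T(K)])\leq Ck$.

Now let $K$ grow from $\{o\}$, one edge at a time, so as to exhaust $T$. The tree $T(\{o\})$ has the shape of $T_0$. Adding an edge to $K$ attaches some terminal edges to the $K_i$, which does not alter the shape, and then folds $n$ copies of that edge together. So $[T(K)]$ moves by bounded steps.

For large $K$ the shape is that of $T$. Indeed, $T$ is obtained from translates of a finite subtree by finitely many orbits of identifications $(g,z)\sim(1,gz)$. Write each such $g$ as a word in the $a_i^{\pm 1}$. The identification holds in $T(K)$ once $K$ contains the images of $z$ under all suffixes of that word. Then $T(K)\to T$ has an equivariant section.

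Finally, for $a_i\in A$ the segment $[o,a_io]\subset T_A$ lies in $K_i$. So $w$ has uniformly bounded translation length in every $T(K)$. By \eqref{eq:short}, each $[T(K)]$ is uniformly close to $\Gamma_A$. Choose nearby elements of $\Gamma_A$, and join consecutive ones by paths of bounded length.
\end{proof}

\section{Twist Projection}\label{sec:twist}

\subsection{The Projection}

If $g$ is conjugate to some $a_i$, let $g^+$ be its fixed vertex or its attracting end in $T_0$. Fix a generator $a$ of one of the factors of $A$.

\begin{definition}[The Twist Projection]
Let $\Phi$ represent $\gamma\in\Gamma$. Project $\Phi^{-1}(a)^+$ and $\Phi^{-1}(a_x)^+$ to the oriented axis of $\Phi^{-1}(w)$ in $T_0$. Divide the signed distance from the first projection to the second by $\|\gamma^{-1}w\|$. The result does not depend on $\Phi$. After adding a constant so that $1\mapsto0$, we obtain the \emph{twist projection} $\pi\co\Gamma\to\R$.
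\end{definition}

For $\gamma\in\Gamma_A$, the number $\pi(\gamma)$ is the coordinate of the projection of $\bp(\gamma)$ to the axis of $w$, measured in periods. In particular $\pi(\lambda_w^i)=i$.

\begin{lemma}[Bounded Image]\label{lem:boundedimage}
The map $\pi$ is Lipschitz. For each $r$ there is $r'$ such that $|\pi(\gamma)-\pi(\gamma')|\leq2$ whenever $d(\gamma,\gamma')\leq r$ and $d(\gamma',\Gamma_A)\geq r'$.
\end{lemma}

\begin{proof}
Let $\Psi$ represent $\gamma'^{-1}\gamma$, chosen from a finite set depending on $r$. It induces a $\Psi$-equivariant quasi-isometry of $T_0$, which carries the data defining $\pi(\gamma)$ close to the data defining $\pi(\gamma')$. The induced map between the two axes takes translation by one period to translation by one period. Up to errors depending only on $r$, it is monotone and commutes with the projections. So if the first signed distance lies between $j$ and $j+1$ periods, then so does the second, up to an additive error $c(r)$. That is,
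$$|\pi(\gamma)-\pi(\gamma')|\leq1+c(r)/\|\gamma'^{-1}w\|.$$
Both claims follow, the second by \eqref{eq:short}.
\end{proof}

It follows from Lemmas~\ref{lem:positions} and~\ref{lem:boundedimage} that the axis of $w$ is a quasigeodesic in $(T_A,d_*)$. By symmetry, so is the axis of $w'$.

\subsection{The Asymptotic Cone}

Fix a nonprincipal ultrafilter and scales $s_k\to\infty$. Let $X$ be the asymptotic cone of $\Gamma$ based at $1$. Let $X_\Lambda$, $Y$, $\cN$ and $\cP$ be the closed subsets of $X$ that are the ultralimits of $\Lambda$, $\Gamma_A$, $N$ and $P$. Let $Z$ be the asymptotic cone of $(T_A,d_*)$, with base point $z_0$. We keep the names $\pi,\bp,\bq$ for the rescaled limit maps.

In a tree, the medians $m(z,z',v)$ and $m(z,z',v')$ either coincide or both lie on $[v,v']$. By Bounded Turning, the median therefore passes to a Lipschitz operation on $Z$ with the same property. The \emph{interval} $J=[z,z']\subset Z$ is the image of $m_J:=m(z,z',\cdot)$. It is the ultralimit of the segments between any representatives of $z$ and $z'$. The space $Z$ need not be connected, but it behaves like a tree in the following ways.

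\begin{lemma}\label{lem:Z}
Let $J=[z,z']$ with $z\neq z'$.
\begin{enumerate}
\item We have $\diam J\leq Cd(z,z')$. The retraction $m_J$ is $C$-Lipschitz, and locally constant off $J$.
\item A sequence from $z$ to $z'$ with steps at most $\delta$ passes within $C\delta$ of every point of $J$. A continuum containing $z$ and $z'$ contains $J$, and in that case $J$ is an arc.
\item If $v$ and $v'$ are close to $z$ and $z'$, then $[v,v']$ is the union of $[m_J(v),m_J(v')]$ and two intervals of small diameter.
\item If $J$ is an arc and $v\in J$, there is an arc starting at $v$ that meets $J$ only at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds in (1) follow from Bounded Turning. If $v\notin J$ and $v'$ is close to $v$, then $[v,v']$ misses $J$, so $m_J(v')=m_J(v)$.

For (2), the intervals between consecutive terms cover $J$. A continuum contains such sequences for every $\delta$, so it contains $J$. Then $J$ is the image of the continuum under $m_J$, and so is itself a continuum. If $v$ lies between $z$ and $z'$, then $[z,v]\cap[v,z']=\{v\}$ by Bounded Turning. So every point of $J$ other than $z$ and $z'$ is a cut point, and $J$ is an arc.

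Part (3) is the limit of the corresponding decomposition in a tree. For (4), represent $v$ by vertices in $A$. The axis of $w$ crosses every orbit of stalks of $T_A$. So three rays leave each such vertex, in distinct directions, along translates of that axis. Their limits are rays that pairwise meet only at $v$. At most two of them meet $J$ in more than $v$.
\end{proof}

Let $\ell\subset Z$ be the limit of the axis of $w$. We identify $\ell$ with $\R$ by counting periods. The projections to the axis converge to a retraction $m_\ell\co Z\to\ell$, which is locally constant off $\ell$. A \emph{translation} of $Z$ is an isometry that is an ultralimit of elements of $A$. A \emph{$w$-line} is a translate of $\ell$. We put
$$\Sigma:=\{\xi\in Y:\bp(\xi)\in\ell\}.$$

\begin{proposition}\label{prop:cone}
The cone $X$ has the following properties.
\begin{enumerate}
\item \textbf{Product}: The map $(\bp,\bq)\co Y\to Z\times Z$ is Lipschitz. It restricts to a bi-Lipschitz identification $\cN=Z\times Z$, under which $\cP=\Sigma\cap\cN=\ell\times Z$.
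\item \textbf{Locally Constant}: On $Y$ we have $\pi=m_\ell\circ\bp$, and $\pi$ is locally constant on $X-\Sigma$.
\item \textbf{Behind a Wall}: Each point of $Y-\cN$ has a neighborhood in $Y$ on which $\bq=\tau\circ\bp$ for a single translation $\tau$.
\item \textbf{Branching Along Walls}: For each translation $\tau$ there is an embedding $e_\tau\co Z\times Z\to X_\Lambda$ with $e_\tau(z,z)=(z,\tau z)$, and with $e_\tau(z,z')\notin\cN$ for $z\neq z'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is Lemma~\ref{lem:positions}.

For (2), let $\xi\notin Y$ and $d(\xi,\xi')<d(\xi,Y)$. Cut geodesics between representatives of $\xi$ and $\xi'$ into pieces of length $r$. Lemma~\ref{lem:boundedimage} gives $|\pi(\xi)-\pi(\xi')|\leq2d(\xi,\xi')/r$ for every $r$. So $\pi$ is locally constant off $Y$. If $\xi\in Y-\Sigma$, then $\pi=m_\ell\circ\bp$ is constant on the intersection of $Y$ with a small ball about $\xi$. Hence $\pi$ is constant along every short geodesic from $\xi$.

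For (3), let $\xi\in Y-\cN$, and let $\xi'\in Y$ be close to $\xi$. By Lemma~\ref{lem:paths}, their representatives are joined by paths in $\Gamma_A$ that avoid $N$. Now apply Lemma~\ref{lem:walls}(1).

For (4), write $\tau=\lim q_k$. Let $e_\tau$ be the restriction to $\cN$ of the limit of left multiplication by $\rho_{q_k}\chi_{yx}\in\Lambda$. By Lemma~\ref{lem:walls}(2), we have $e_\tau(z,z)=(z,\tau z)$, and $e_\tau(z,z')$ has positions $(z,\tau z)$. If the latter point lies in $\cN$, it therefore equals $e_\tau(z,z)$.
\end{proof}

\section{Rectangles in the Asymptotic Cone}\label{sec:rectangles}

An arc in $Z$ is \emph{$w$-free} if it contains no nondegenerate subarc of a $w$-line. A \emph{rectangle} is a product of arcs $I\times J\subset\ell\times Z=\cP$, and it is \emph{$w$-free} if $J$ is. We identify each rectangle with a Euclidean one, respecting the product. A \emph{coordinate segment} is horizontal, meaning that $\bq$ is constant on it, or vertical, meaning that $\pi$ is constant on it.

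We use one standard consequence of the unicoherence of the disk. Let $u$ be a continuous function on a closed disk, with $u<c$ on one connected set and $u>c$ on another. Then some component of $u^{-1}(c)$ separates the two sets.

\subsection{Branching Arcs}

A disk $\Delta\subset X$ is \emph{attached} to a set $Q$ along an arc $\sigma$ if $\Delta\cap Q=\sigma\subset\partial\Delta$.

\begin{lemma}[Staircase]\label{lem:staircase}
Let $Q=I\times J$ be a $w$-free rectangle. Suppose a disk $\Delta$ is attached to $Q$ along an arc $\sigma$ in the interior of $Q$. Then every compact subarc $\sigma_0$ of the interior of $\sigma$ is a finite union of coordinate segments.
\end{lemma}

\begin{proof}
Put $\mu:=m_J\circ\bq$. The map $(\pi,\mu)$ is continuous on $\Sigma$ and is the identity on $Q$. Write $\Delta=\sigma\times[0,1]$ with $\sigma=\sigma\times\{0\}$. After shrinking the second factor, we may assume that $\pi(\Delta)\subset I$. We may also assume that $(\pi,\mu)$ takes no value in $\sigma_0$ on the lateral sides $\partial\sigma\times[0,1]$.

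The function $\mu$ is locally constant on $(\Delta-\sigma)\cap\Sigma$. At a point of $\cP$, this holds because $\bq\notin J$. Near a point outside $\cP$, Proposition~\ref{prop:cone}(3) shows that $\bq$ takes values in one $w$-line. That line meets $J$ in at most one point, so $m_J$ is constant on it. In particular, $\mu$ takes a finite set $V$ of values on $(\sigma\times\{1\})\cap\Sigma$.

Let $\beta\subset\sigma_0$ be a subarc at whose endpoints $\pi$ takes different values. We claim that $\beta$ meets $I\times V$. Choose $c$ between those values, so that $c\notin\pi(\Delta-\Sigma)$ and $\sigma$ contains no vertical segment at level $c$. Only countably many $c$ are excluded. Some continuum $E\subset\Delta\cap\pi^{-1}(c)\subset\Sigma$ separates the endpoints of $\beta$ in $\Delta$.

The set $\mu(E-\sigma)$ is countable. If $\mu(E)$ were a nondegenerate arc, the compact set $\mu(E\cap\sigma)$ would be all of it, contrary to the choice of $c$. So $(\pi,\mu)$ is constant on $E$. Its value is a point of $\beta$, since $E$ meets $\beta$. Now $E$ also meets $\partial\Delta-\beta$. It cannot do so in $\sigma$, where $(\pi,\mu)$ is injective, or in a lateral side. So it meets $\sigma\times\{1\}$, and the claim follows.

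Thus each component of $\sigma_0-(I\times V)$ is vertical. Except at the ends of $\sigma_0$, each one joins two distinct lines of $I\times V$. By uniform continuity there are finitely many components. The rest of $\sigma_0$ is horizontal.
\end{proof}

\subsection{Images of Rectangles}

In this subsection $g$ is a homeomorphism of $X_\Lambda$, the rectangle $Q$ is $w$-free, and $u:=\pi\circ g$. Call $c\in\R$ \emph{regular} if it is not a value of $u$ on $Q-g^{-1}(\Sigma)$. All but countably many $c$ are regular.

By Proposition~\ref{prop:cone}(3), there is a countable set $\mathcal T$ of translations such that each point of $g(Q)\cap(\Sigma-\cP)$ satisfies $\bq=\tau(\pi)$ for some $\tau\in\mathcal T$. Let $c$ be regular, and let $E\subset Q\cap u^{-1}(c)$ be a continuum. Then $\bq$ takes countably many values on $g(E)-\cP$, while $g(E)\cap\cP$ is compact. Hence
\begin{equation}\label{eq:level}
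\{c\}\times\bq g(E)\subset g(E)\qquad\text{whenever $\bq g(E)$ is not a point.}
\end{equation}

\begin{lemma}[Thickening]\label{lem:thickening}
The following holds for all but countably many $c$. If $J'$ is an arc with $\{c\}\times J'\subset g(Q)$, then each interior point of $\{c\}\times J'$ is interior to a rectangle $I'\times J''\subset g(Q)$ with $J''\subset J'$.
\end{lemma}

\begin{proof}
Take a countable dense subset of the compact set $\bq(g(Q)\cap\Sigma)$. By Lemma~\ref{lem:Z}(3), the medians of its triples are dense in every arc of that compact set. Let $\mathcal J$ be the countable family of arcs whose endpoints are such medians. For $J_1\in\mathcal J$, put $L(J_1):=\{c:\{c\}\times J_1\subset g(Q)\}$. Discard the countably many $c$ that lie in some $L(J_1)$ and are isolated in it from one side.

Let $z$ be interior to $J'$. Choose $J_1\in\mathcal J$ inside $J'$, and an arc $J''$ in the interior of $J_1$, with $z$ interior to $J''$. Take $c'\in L(J_1)$ slightly larger than $c$. Let $J_1\times[0,1]\to Q$ be the straight line homotopy from $g^{-1}(c,\cdot)$ to $g^{-1}(c',\cdot)$. It moves points only slightly.

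Let $c''\in(c,c')$ be regular. Some continuum at level $c''$ separates $J_1\times\{0\}$ from $J_1\times\{1\}$, and so joins the other two sides. Let $E\subset Q$ be its image. The set $\bq g(E)$ contains points close to both ends of $J_1$, so it contains $J''$ by Lemma~\ref{lem:Z}. By \eqref{eq:level}, we get $\{c''\}\times J''\subset g(Q)$. Taking the closure gives $[c,c']\times J''\subset g(Q)$. The same argument applies below $c$.
\end{proof}

\begin{lemma}[Two Directions]\label{lem:two}
Let $R=I'\times J'$ be a rectangle contained in $g(Q)$. Then $R$ is $w$-free, and $g^{-1}\co R\to Q$ is a product map, possibly exchanging the factors.
\end{lemma}

\begin{proof}
Let $\sigma$ be an arc in the interior of $R$ that is horizontal, vertical, or contained in a \emph{wall} $\{(c,\tau c):c\in\ell\}$. Some disk in $X_\Lambda$ is attached to $R$ along $\sigma$. For a coordinate segment, take its product with an arc from Lemma~\ref{lem:Z}(4). For a wall, take the image under $e_\tau$ of a parallelogram in $\ell\times\ell$ with one side on the diagonal.

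By invariance of domain, the interior of $R$ is open in $g(Q)$, and its preimage is interior to $Q$. So a thin enough part of the disk is attached to $g(Q)$ along $\sigma$. By Lemma~\ref{lem:staircase}, the arc $g^{-1}(\sigma)$ is locally a finite union of coordinate segments.

At a point of $Q$ there are only four germs of coordinate rays. Suppose $J'$ contained a subarc of a $w$-line. After adjusting $\tau$ by a translation along $\ell$, a wall would cross the interior of $R$. Together with a horizontal and a vertical segment, it would produce six distinct germs at one point. So $R$ is $w$-free.

At each interior point of $R$, the four coordinate germs go bijectively to the four coordinate germs in $Q$. A homeomorphism of planar domains preserves or reverses their cyclic order. So opposite germs go to opposite germs, and the staircases have no corners. Thus $g^{-1}$ takes coordinate segments to coordinate segments, and crossing ones to perpendicular ones.
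\end{proof}

\begin{proposition}[Transport]\label{prop:transport}
Suppose $g$ maps a nondegenerate coordinate segment $\beta\subset Q$ onto a horizontal segment of $\cP$. Then every coordinate segment of $Q$ that meets $\beta$ perpendicularly is mapped into $\cP$, and $u$ is constant on it.
\end{proposition}

\begin{proof}
Passing to subrectangles, we may assume that $\beta$ is a side of $Q$. Write $g(\beta)=[c_0,c_1]\times\{z\}$. Let $c\in(c_0,c_1)$ be regular and satisfy Lemma~\ref{lem:thickening}. Some continuum $E\subset Q\cap u^{-1}(c)$ separates the endpoints of $\beta$. It contains the point $\xi_c:=g^{-1}(c,z)$ and a point $\eta_c\in\partial Q-\beta$.

Put $E_0:=g^{-1}(\{c\}\times\bq g(E))$. Either $E_0=\{\xi_c\}$ or \eqref{eq:level} applies. In both cases $E_0=E\cap g^{-1}(\cP)$. This set is arcwise connected by Lemma~\ref{lem:Z}(2). By Lemmas~\ref{lem:thickening} and~\ref{lem:two}, every arc in it is a coordinate segment whose image under $\bq g$ is $w$-free. Since $u$ is injective on $\beta$, the set $E_0$ is a point or a segment leaving $\xi_c$ perpendicularly to $\beta$. So $\bq g(E)$ is a point or a $w$-free arc.

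Suppose $\eta_c\notin E_0$. Then $\bq g(\eta_c)=\tau(c)$ for some $\tau\in\mathcal T$. The set $\bq g(E)$ contains $[z,\tau(c)]$, which contains the part of $\tau\ell$ between $\tau(c)$ and the projection of $z$. That part must be a point. So $\tau$ determines $c$, and this case occurs for only countably many $c$.

For the remaining $c$, the set $E_0$ is the whole perpendicular segment through $\xi_c$. These $c$ are dense, and the proposition follows by continuity.
\end{proof}

\subsection{From Sublinear to Bounded}

\begin{lemma}\label{lem:plane}
Let $\ell'\subset Z$ be the limit of the axis of $w'$, and put $\Pi:=\ell\times\ell'$. Let $g$ be a bi-Lipschitz homeomorphism of $X_\Lambda$. If $g(\Pi)$ lies in a bounded neighborhood of $\cP$, then $g(\Pi)\subset\cP$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rigid}(2), the axis of $w'$ has uniformly bounded overlap with the translates of the axis of $w$. So every rectangle in $\Pi$ is $w$-free. Put $u:=\pi\circ g$, and choose $\psi\co\Pi\to Z$ with $(u,\psi)$ at bounded distance from $g$. Then $(u,\psi)$ is a quasi-isometric embedding, and $\psi$ is at bounded distance from $\bq g$ wherever the latter is defined.

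First, $u$ is unbounded on every half-plane. Otherwise $\psi$ would embed a half-plane quasi-isometrically in $Z$. The two halves of the boundary of a large square would give two sequences with bounded steps between the same points $z,z'$, close to each other only near their ends. By Lemma~\ref{lem:Z}(2), all of $[z,z']$ would lie near $z$ or $z'$. But the retraction onto $[z,z']$ turns either sequence into one with bounded steps inside $[z,z']$, a contradiction.

Call a strip between two parallel coordinate lines \emph{good} if $g$ maps it into $\cP$ and $u$ is a strictly monotone function of the transverse coordinate alone. Good strips cannot cross, so they are all parallel. Let $S$ be the closure of their union. It suffices to show that $S=\Pi$.

Suppose $U$ is a component of $\Pi-S$. We claim that some rectangle $Q\subset U$ contains, for an interval of values $c$, a continuum at level $c$ of large diameter. If $U$ contains a half-plane, then since $u$ is Lipschitz and unbounded there, $U$ contains two large disks on which the ranges of $u$ are disjoint. Take $Q$ to contain both, and take continua separating them.

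Otherwise $U$ is a strip. Its boundary lines map to $\{c_1\}\times\ell_1$ and $\{c_2\}\times\ell_2$, where $\ell_1,\ell_2\subset Z$ are bi-Lipschitz lines at bounded distance from each other. These lines meet: if they were disjoint, the retraction onto a long subarc of $\ell_1$ would be constant on $\ell_2$, although it is uniformly Lipschitz. Since $g$ is injective, $c_1\neq c_2$. Take $Q$ long and almost as wide as $U$, and take continua separating its long sides. This proves the claim.

On such a continuum at a regular level, $\bq g$ is not constant. Now \eqref{eq:level} and Lemmas~\ref{lem:thickening} and~\ref{lem:two} give a segment $\beta\subset Q$ as in Proposition~\ref{prop:transport}. Applying that proposition to larger and larger rectangles gives a good strip containing $\beta$. This contradicts $\beta\subset U$.
\end{proof}

\begin{corollary}[Stability]\label{cor:stability}
For each $\kappa$ there are $\epsilon>0$ and $D$ with the following property. If $L\geq1$ and a $\kappa$-quasi-isometry $h$ of $\Lambda$ satisfies $d(h(\lambda_w^i\rho_{w'}^j),P)\leq\epsilon L$ for $|i|,|j|\leq L$, then $d(h(1),P)\leq D$.
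\end{corollary}

\begin{proof}
Otherwise there are counterexamples $h_k,L_k$ with $\epsilon=1/k$ and $D=k$. Put $\delta_k(i,j):=d(h_k(\lambda_w^i\rho_{w'}^j),P)$. Start at $v=(0,0)$. As long as some $v'$ within sup-distance $k\delta_k(v)/4$ of $v$ has $\delta_k(v')>2\delta_k(v)$, move to $v'$. The radii used sum to at most $L_k/2$. So we stop at a point $v_k$, with $s_k:=\delta_k(v_k)>k$, such that $\delta_k\leq2s_k$ within distance $ks_k/4$ of $v_k$.

Precompose $h_k$ with a left translation so that $v_k$ becomes the origin. Postcompose with an element of $P$ so that $1$ is a point of $P$ nearest to $h_k(1)$. At the scales $s_k$, the limit is a bi-Lipschitz homeomorphism $g$ of $X_\Lambda$. It maps $\Pi$ into the $2$-neighborhood of $\cP$, and maps the origin to a point at distance $1$ from $\cP$. This contradicts Lemma~\ref{lem:plane}.
\end{proof}

\section{Local Determination Theorem}\label{sec:local}

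The results so far remain true when $(\lambda,\bp,w)$ and $(\rho,\bq,w')$ are exchanged. This includes the based case, because the embeddings $e_\tau$ serve for both versions. We use this symmetry freely. We write $|b|$ for the word length of $b\in A$. For $\gamma\in\Lambda$, we write $h^\gamma$ for the map $\xi\mapsto\gamma^{-1}h(\gamma\xi)$.

\subsection{Preserving the Other Factor}

Fix $b_0\in A$ that preserves neither the axis of $w$ nor the axis of $w'$.

\begin{proposition}\label{prop:other}
For each $\kappa$ there is $D'$ with the following property. Let $\alpha\in\PA(A)$, let $\omega$ lie in the $\Aut(A)$-orbit of $w'$, and let $D_0,r\geq0$. Let $L$ be sufficiently large in terms of these data. Suppose a $\kappa$-quasi-isometry $h$ of $\Lambda$ moves the points
$$\lambda_{\alpha(w)}^i\quad\text{and}\quad\lambda_{\alpha(b_0wb_0^{-1})}^i,\qquad|i|\leq L,$$
by at most $D_0$. Then $d(h(\rho_v\alpha),\rho(A)\alpha)\leq D'$ for all $v=\omega^jb$ with $|j|\leq2L$ and $|b|\leq r$.
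\end{proposition}

Note that $D'$ depends on neither $\alpha$ nor $D_0$.

\begin{proof}
Let $D$ be as in Corollary~\ref{cor:stability}. We first show that if $L$ is large and $h$ moves $\lambda_w^i$ by at most $D_0$ for $|i|\leq L$, then $d(h(\rho_v),P)\leq D$ for all $v$ as above.

Suppose $h_k,v_k,L_k$ are counterexamples with $L_k\to\infty$. At the scales $L_k$, the $h_k$ converge to a homeomorphism $g$ of $X_\Lambda$ that fixes $[-1,1]\times\{z_0\}$ pointwise. Take any $|i_k|,|j_k|\leq L_k$, and let $(c,z)$ be the limit of $\rho_{v_k}\lambda_w^{i_k}\rho_{w'}^{j_k}$. There is a path from $z_0$ to $z$ that follows the limit of the axis of $\omega$ and then a limit of translates of the axis of $w'$. By Lemma~\ref{lem:rigid}(2), this path projects to a single point of each $w$-line. So $[z_0,z]$ is a point or a $w$-free arc. Proposition~\ref{prop:transport} gives $g(c,z)\in\cP$. Hence the maps $h_k(\rho_{v_k}\,\cdot\,)$ satisfy the hypothesis of Corollary~\ref{cor:stability} for almost all $k$ in the sense of the ultrafilter. This is a contradiction.

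Now let $\gamma$ be $\alpha$ or $\alpha\lambda_{b_0}$. The map $h^\gamma$ moves $\lambda_w^i$, for $|i|\leq L$, by an amount bounded in terms of $D_0$, $\kappa$ and $\alpha$. Apply the first step to $h^\gamma$ and $\alpha^{-1}(v)$. We find that $\alpha^{-1}h(\rho_v\alpha)$ lies within a distance depending only on $\kappa$ of both $P$ and $\lambda_{b_0}P$. If $\lambda_w^i\rho_q$ is boundedly close to $\lambda_{b_0}\lambda_w^{i'}\rho_{q'}$, then $w^{-i}b_0w^{i'}$ lies in a finite set. By the choice of $b_0$, this bounds $i$. So $\alpha^{-1}h(\rho_v\alpha)$ is uniformly close to $\rho(A)$.
\end{proof}

\begin{corollary}\label{cor:tame}
If a $\kappa$-quasi-isometry $h$ of $\Lambda$ is at finite distance from the identity on $\lambda(A)\cup\rho(A)$, then it moves the points of $H$ by an amount bounded in terms of $\kappa$.
\end{corollary}

\begin{proof}
For $\gamma\in H$, the map $h^\gamma$ satisfies the same hypothesis, since both subgroups are normal in $H$. Apply Proposition~\ref{prop:other} and its symmetric version, with $\alpha=1$ and $v=1$. They show that $h^\gamma(1)$ is uniformly close to both $\rho(A)$ and $\lambda(A)$. These subgroups intersect trivially, so $h^\gamma(1)$ is uniformly close to $1$.
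\end{proof}

\subsection{Rigidity Under Slides}

A \emph{slide} is an element of $\PA(A)$ that fixes some $B_k$ and sends $a_k$ to $u^{-1}a_ku$, with $u\in B_k$. The identity counts as a slide.

\begin{lemma}[Slides]\label{lem:slides}
Let $f\co A\to A$. Suppose that for every slide $\alpha$, the map $\alpha^{-1}f\alpha$ is at finite distance from a quasi-isometric embedding whose constants do not depend on $\alpha$. Then $f$ is at finite distance from a left translation.
\end{lemma}

\begin{proof}
The map $f$ induces an embedding of $\partial A$, which we also call $f$. Fix $k$. Deleting the open stalks of type $k$ cuts $T_A$ into \emph{$k$-pieces}. These are the translates of $M_k$ and of the minimal $B_k$-subtree. For $u\in B_k$, let $T_u$ be the tree obtained by moving the foot of each $k$-stalk from its vertex $v\in A$ to $vu$. This is $T_A$ with the action twisted by a slide. So the boundary map $f$ extends to a quasi-isometric embedding of each $T_u$, with uniform constants. Consequently, the distance in $T_u$ between the medians of two triples of distinct boundary points is uniformly comparable to that between the medians of their images.

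\emph{Step 1: Two triples have medians in the same $k$-piece if and only if their images do.} A boundary point is either an end of a given piece or leaves it through a stalk. This information does not depend on $u$, so neither does the piece containing a median. Choose $\eta\in\partial B_k$ with trivial stabilizer and outside the $A$-orbits of the twelve boundary points involved. This is possible because $\partial B_k$ is uncountable. Let $u\to\eta$. The feet $vu$ converge to pairwise distinct points $v\eta$, none of which is among the twelve. So each of the four medians is eventually constant in its piece.

Two medians in the same piece therefore stay at bounded distance. For two in different pieces, the segment between them contains a segment from a fixed point to a foot $vu$, or between two distinct feet in one piece. Its length tends to infinity. This proves Step 1.

\emph{Step 2: A map on vertices.} Deleting all open stalks cuts $T_A$ into \emph{cells}, namely the points of $A$ and the translates of the $M_k$. By Step 1, $f$ induces an injection $\bar f$ from the cells that contain a median to the set of cells. Two cells are separated by a $k$-stalk exactly when their images are.

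Every $v\in A$ is a median, since $A$ has at least three factors. For each $k$, the cells $v$ and $va_k$ are separated by $k$-stalks only. A translate of $M_j$, on the other hand, is separated from every other cell by a $j$-stalk. Hence $\bar f(v)\in A$, and $\bar f$ maps $vG_k$ injectively into $\bar f(v)G_k$ for every $k$. In particular $\bar f$ preserves the sequence of factors in normal forms. It is at bounded distance from $f$.

\emph{Step 3: $\bar f$ is a left translation.} Fix $v$, $k$, and a triple $\theta$ in $\partial B_k$. For $u\in B_k$, the medians of $vu\theta$ and $va_ku\theta$ are at uniformly bounded distance in $T_u$. So are the medians of their images. These lie in the distinct pieces containing $\bar f(v)$ and $\bar f(va_k)$, and the first is uniformly close to $\bar f(vu)$. In $T_u$, the path between those pieces leaves the first one at $\bar f(v)u$. Hence $\bar f(vu)$ is uniformly close to $\bar f(v)u$ in $T_A$.

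Let $b\neq1$ lie in a factor of $B_k$, and choose $u$ with first syllable $b$ and with many syllables. Then $\bar f(v)^{-1}\bar f(vu)$ also has first syllable $b$. By Step 2, its first syllable is $\bar f(v)^{-1}\bar f(vb)$. So $\bar f(vb)=\bar f(v)b$. As $k$ varies, this covers every factor of $A$.
\end{proof}

\begin{corollary}\label{cor:slides}
For each $\kappa$ there is $D_1$ with the following property. For each $r_1$ there are $r_2$ and a finite set $\mathcal S$ of slides such that, whenever a $\kappa$-quasi-isometry $h$ of $\Lambda$ satisfies
$$d(h(\rho_b\alpha),\rho(A)\alpha)\leq D'\qquad\text{for all }\alpha\in\mathcal S\text{ and }|b|\leq r_2,$$
there is $e\in A$ with $d(h(\rho_b),\rho_{eb})\leq D_1$ for all $|b|\leq r_1$.
\end{corollary}

\begin{proof}
Suppose first that $h$ is a $(\kappa,\kappa)$-quasi-isometric embedding satisfying the inequality for all slides and all $b$. Choose $f_\alpha(b)\in A$ with $h(\alpha\rho_b)$ within $D'$ of $\alpha\rho_{f_\alpha(b)}$. The maps $f_\alpha$ are coarse embeddings of $A$, with control functions independent of $\alpha$. A coarse embedding between trees is a quasi-isometric embedding with controlled constants, because the image of a geodesic cannot return near a point after a long time. Moreover $\alpha^{-1}f_1\alpha$ is at finite distance from $f_\alpha$. By Lemma~\ref{lem:slides}, the map $f_1$ agrees on $\partial A$ with a left translation. Every point of $A$ is a median, so $f_1$ is uniformly close to that translation. This defines $D_1$.

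If the corollary failed for some $r_1$, there would be counterexamples with $r_2\to\infty$ and with $\mathcal S$ exhausting the slides. Multiply them on the left by elements of $\rho(A)$ so that $h(1)$ is bounded. A pointwise limit of a subsequence then contradicts the first paragraph.
\end{proof}

\subsection{Continuation Along $H$}

\begin{proposition}[Doubling]\label{prop:doubling}
For all $\kappa$ and $D_0$ there is $r$ such that a $\kappa$-quasi-isometry $h$ of $\Lambda$ that moves each point of the $r$-ball about $1$ by at most $D_0$ is at finite distance from the identity on $H$.
\end{proposition}

\begin{proof}
We may assume $D_0\geq D_1$. Nontrivial conjugacy classes of $A$ are infinite. So there is $r_1$ such that any $e\neq e'$ in $A$ satisfy $d(\rho_{eb},\rho_{e'b})>2D_0$ for some $|b|<r_1$, and likewise for $\lambda$. Take $r_2$ and $\mathcal S$ from Corollary~\ref{cor:slides}, large enough for its symmetric version too. Put
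$$\Omega:=\{\alpha(w),\alpha(b_0wb_0^{-1}):\alpha\in\mathcal S\},\qquad\Omega':=\{\alpha(w'),\alpha(b_0w'b_0^{-1}):\alpha\in\mathcal S\},$$
and let $r_3$ bound the lengths of these elements. Say that $h$ is \emph{$L$-good} if it moves $\lambda_\omega^i$ and $\rho_{\omega'}^i$ by at most $D_0$, for all $\omega\in\Omega$, $\omega'\in\Omega'$ and $|i|\leq L$.

Let $L_0$ be large enough for Proposition~\ref{prop:other} and its symmetric version, for all these data and the radius $r_2+r_3$. Choose $r$ so large that $h$ is $L_0$-good and moves $\lambda_b$ and $\rho_b$ by at most $D_0$ for $|b|\leq r_1$.

Suppose $h$ is $L$-good with $L\geq L_0$. The set
$$V:=\{\omega^jb:\omega\in\Omega',\ |j|\leq2L,\ |b|\leq r_3\}$$
is connected in the Cayley graph of $A$. For $v\in V$, Proposition~\ref{prop:other} shows that Corollary~\ref{cor:slides} applies to $h(\rho_v\,\cdot\,)$. So there is $e_v\in A$ with
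$$d(h(\rho_{vb}),\rho_{e_vvb})\leq D_1\qquad\text{for }|b|\leq r_1.$$
By the choice of $r_1$, we have $e_1=1$, and $e_v=e_{v'}$ for adjacent $v,v'\in V$. Hence $h$ moves all of $\rho(V)$ by at most $D_1\leq D_0$. Together with the symmetric statement, this shows that $h$ is $2L$-good.

So $h$ is $L$-good for every $L$. We may now repeat the last paragraph with $r_3$ replaced by any radius, taking $L$ correspondingly large. This shows that $h$ moves all of $\rho(A)$ and $\lambda(A)$ by at most $D_1$. Corollary~\ref{cor:tame} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:finite}
Consider the $\kappa$-quasi-isometries of $\Lambda$ that send $1$ into a given finite set. Their restrictions to $H$ fall into finitely many classes modulo finite distance.
\end{corollary}

\begin{proof}
They have finitely many restrictions to any ball. If two of them agree on a large ball, apply Proposition~\ref{prop:doubling} to the composition of one with a quasi-inverse of the other.
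\end{proof}

\subsection{Continuation to the Whole Group}

For a factor $G_k$ of $A$, put
$$H_{xyk}:=\langle\chi_{ij}:j\neq x,y,k\rangle\leq H_{xy}\cap H_{ky}.$$
This group contains $\lambda(B_k)$, $\rho(B_k)$, and the slides of $a_k$.

\begin{lemma}[Extension]\label{lem:extension}
If a quasi-isometry $h$ of $\Lambda$ is at finite distance from the identity on $H_{xyk}$ for every $k\neq x,y$, then it is at finite distance from the identity on $H_{xy}$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:finite}, the maps $h(\gamma)^{-1}h(\gamma\,\cdot\,)$ with $\gamma\in\rho(A)$ fall into finitely many classes on $H$. Suppose $\gamma$ and $\gamma'$ give the same class, and put $\theta:=h(\gamma)h(\gamma')^{-1}$. Then $h(\gamma\xi)$ is at bounded distance from $\theta h(\gamma'\xi)$ as $\xi$ ranges over $H$. Elements $\xi\in\lambda(B_k)$ commute with $\gamma$ and $\gamma'$, so for these $\xi$ both $h(\gamma\xi)$ and $h(\gamma'\xi)$ are at bounded distance from $\xi$. Thus $\xi^{-1}\theta\xi$ takes finitely many values on $\lambda(B_k)$. By Lemma~\ref{lem:centralizer}, $\theta\in\rho(A)$.

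It follows that there is $f\co A\to A$ with $h(\rho_v)$ at bounded distance from $\rho_{f(v)}$. It is a coarse embedding, and hence a quasi-isometric embedding. As $\alpha$ ranges over the slides, $h^\alpha(1)$ stays bounded. By Corollary~\ref{cor:finite}, the maps $h^\alpha$ fall into finitely many classes on $H$. So the maps $\alpha^{-1}f\alpha$ fall into finitely many classes modulo finite distance. By Lemma~\ref{lem:slides}, $f$ is at finite distance from left translation by some $e\in A$. It is also at finite distance from the identity on $B_k$. So $e$ has finitely many $B_k$-conjugates, and $e=1$.

Hence $h$ is at finite distance from the identity on $\rho(A)$, and by symmetry on $\lambda(A)$. Apply Corollary~\ref{cor:tame}.
\end{proof}

\begin{theorem}[Local Determination]\label{thm:local}
Let $\Lambda$ be as in Theorem~\ref{thm:main}. For every $\kappa$ there is $D$, and for every $\kappa$ and $D_0$ there is $r$, with the following property. A $\kappa$-quasi-isometry of $\Lambda$ that moves each point of the $r$-ball about the identity by at most $D_0$ moves each point of $\Lambda$ by at most $D$.
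\end{theorem}

\begin{proof}
Let $h$ be the quasi-isometry. Call $\gamma\in\Lambda$ \emph{settled} if $h^\gamma$ is at finite distance from the identity on $H_{xy}$ for every admissible pair. If $r$ is large, then $1$ is settled by Proposition~\ref{prop:doubling}.

Suppose $\gamma$ is settled, and let $s=\chi_{ij}^{\pm1}$ be a generator of $\Lambda$. Let $(x,y)$ be admissible. If $j\neq x,y$, then $sH_{xy}=H_{xy}$, so $h^{\gamma s}$ is at finite distance from the identity on $H_{xy}$. Otherwise we may assume $j=x$. This is forced in the based case, and follows by symmetry in the outer case. For each $k\neq x,y$, the pair $(k,y)$ is admissible and $sH_{xyk}\subset H_{ky}$. So $h^{\gamma s}$ is at finite distance from the identity on every $H_{xyk}$, and hence on $H_{xy}$ by Lemma~\ref{lem:extension}. Thus $\gamma s$ is settled.

It follows that every $\gamma$ is settled. Corollary~\ref{cor:tame} bounds $d(h(\gamma),\gamma)=d(h^\gamma(1),1)$ in terms of $\kappa$.
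\end{proof}

\section{Quasi-isometric Rigidity Theorem}\label{sec:main}

\begin{theorem}[Quasi-isometric Rigidity]\label{thm:main}
Let $G$ be a free product of $n$ nontrivial cyclic groups. Let $\Lambda=\PO(G)$ with $n\geq 6$, or $\Lambda=\PA(G)$ with $n\geq 5$. If at most one factor has order $2$, both bounds may be lowered by one. Then:
\begin{enumerate}
\item the natural map $\Comm(\Lambda)\to\QI(\Lambda)$ is an isomorphism; and
\item every finitely generated group quasi-isometric to $\Lambda$ has a finite index subgroup which maps with finite kernel onto a finite index subgroup of $\Lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
An element whose left translation is at finite distance from the identity has finite conjugacy class. By Lemma~\ref{lem:centralizer}, it lies in $\lambda(A)\cap\rho(A)=1$. So we may regard $\Lambda$ as a subgroup of $\QI(\Lambda)$. Theorem~\ref{thm:local} has two consequences.
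\begin{enumerate}
\item[(a)] Two $\kappa$-quasi-isometries at finite distance are at distance bounded in terms of $\kappa$.
\item[(b)] The $\kappa$-quasi-isometries lie in finitely many cosets $\Lambda f\subset\QI(\Lambda)$.
\end{enumerate}
For (b), normalize by left translations so that $1\mapsto1$, and argue as in Corollary~\ref{cor:finite}.

Let $f$ be a quasi-isometry. The maps $f\gamma$ with $\gamma\in\Lambda$ have the same constants as $f$. By (b), the coset $\Lambda f$ is fixed under right multiplication by a finite index subgroup $\Lambda'\leq\Lambda$. So $\theta(\gamma):=f\gamma f^{-1}$ defines an injective homomorphism $\Lambda'\to\Lambda$. By (a), $f(\gamma)$ is uniformly close to $\theta(\gamma)f(1)$, and hence to $\theta(\gamma)$. Since $f(\Lambda')$ is coarsely dense, $\theta(\Lambda')$ has finite index. Thus $f$ comes from a commensuration. Conversely, if a commensuration $\theta$ is at finite distance from the identity, then $\theta(\gamma)^{-1}\gamma$ takes finitely many values. So $\theta$ fixes a finite index subgroup. This proves (1).

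Let $\Xi$ be a finitely generated group with a quasi-isometry $\phi\co\Xi\to\Lambda$. Conjugating left translations by $\phi$ gives a homomorphism $\theta\co\Xi\to\QI(\Lambda)$, whose image is represented by quasi-isometries with uniform constants. By (b), the subgroup $\Xi':=\theta^{-1}(\Lambda)$ has finite index. By (a), $\theta(\xi)$ is uniformly close to $\phi(\xi)$ for $\xi\in\Xi'$. So $\theta\co\Xi'\to\Lambda$ is a quasi-isometry, which means that it has finite kernel and an image of finite index.
\end{proof}

\begin{corollary}\label{cor:main}
The conclusions of Theorem~\ref{thm:main} hold for $LB_n$ with $n\geq4$, for $\Aut(W_n)$ with $n\geq5$, and for $\Out(W_n)$ with $n\geq6$. For $n\geq 6$, every quasi-isometry of $\Out(W_n)$ is at bounded distance from a left translation.
\end{corollary}

\begin{proof}
Both conclusions pass to overgroups of finite index. By \cite[Theorem 1.1]{Gue}, for $n\geq5$ every commensuration of $\Out(W_n)$ is conjugation by an element of $\Out(W_n)$. Such a conjugation is at bounded distance from left translation by the same element.
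\end{proof}

\section{Future Directions}\label{sec:future}

Our proof needs the groups $B_k$ not to be virtually cyclic. Among the main examples, it therefore says nothing about $\Out(W_4)$, $\Out(W_5)$, $\Aut(W_4)$, $\PO(F_4)$ or $LB_3$. The group $\Out(W_5)$ is a natural next case, since its commensurator is known. For it, only Lemmas~\ref{lem:centralizer}, \ref{lem:slides} and~\ref{lem:extension} need substitutes.

Theorem~\ref{thm:main} turns the computation of $\QI(LB_n)$ into an algebraic problem. We have not computed the commensurator here.

We used the surjectivity of quasi-isometries in Lemma~\ref{lem:two}, and again when comparing two maps that agree on a ball. Must a quasi-isometric embedding of one of these groups into itself be coarsely surjective, as Bowditch \cite{Bow} proved for mapping class groups?

Finally, one can ask the same questions for free products of arbitrary finitely generated groups. The space $Z$ then need not be tree-like, so Section~\ref{sec:rectangles} would require a new argument.

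\end{document}
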